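\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{hypo}{Hypothesis}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathbb B}
\newcommand{\one}{\mathbf 1}
\newcommand{\at}{\mathrm{at}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ba}{\mathbf a}
\newcommand{\br}{\mathbf r}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
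\DeclareMathOperator{\Ran}{Ran}

\title{Casimir--Polder Forces at Arbitrary Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a spinless hydrogen atom in the Pauli--Fierz model, with no infrared cutoff, no dipole approximation and no restriction on the charge. We prove that a perfect conductor of arbitrary shape at distance $R$ lowers its energy by an explicit multiple of $R^{-4}$, up to $o(R^{-4})$. For a plane wall this is the law of Casimir and Polder. We also prove the $R^{-7}$ law for two atoms, at every coupling for which the molecule dissociates into neutral fragments. The proofs combine a low-energy decomposition with a Gaussian approximation of the functional integral.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the long-range forces acting on a hydrogen atom in non-relativistic quantum electrodynamics. Casimir and Polder \cite{CP} predicted in 1948, by formal perturbation theory, that retardation changes the decay of these forces. The energy of an atom at distance $R$ from a conducting wall should behave like $-R^{-4}$ rather than $-R^{-3}$, and that of two atoms like $-R^{-7}$ rather than $-R^{-6}$. The derivation of these laws from the Pauli--Fierz Hamiltonian is an open problem discussed in \cite{MS1,MS2,Mi,Ol}. The published theorems known to us concern simplified Hamiltonians, or single terms of a formal expansion.

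We prove both laws without any smallness assumption on the charge. The first is obtained for a perfect conductor of any shape, with no condition on its boundary. The second is obtained whenever two neutral atoms have lower energy than a pair of ions. In both cases the atom enters only through its electric and magnetic polarizabilities, computed with its photon cloud.

The force is produced by photons of energy $1/R$, at the edge of the continuous spectrum, and $1/R$ is the only small parameter. We control this region with the low-energy decomposition that Barbaroux, Faupin and Guillot \cite{BFG} used to prove local decay for weak interactions. Here it yields local decay in imaginary time, uniformly in an infrared cutoff. This allows us to replace the dressed atom by a Gaussian process in the functional integral, with an error smaller than the Casimir--Polder energy.

Section \ref{S2} defines the Hamiltonians, states the results and compares them with earlier work. Section \ref{S3} sets up the functional integrals. The low-energy decomposition is carried out in Section \ref{S4} and the Gaussian approximation in Section \ref{S5}. The two laws are proved in Section \ref{S6}. Appendix \ref{A} evaluates the constants, and Appendix \ref{AB} discusses the dissociation hypothesis.

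\section{The model and the results}\label{S2}

\subsection{The model}

\subsubsection{The isolated atom}
We use Heaviside--Lorentz units with $\hbar$, $c$ and the electron mass equal to $1$. The electron is spinless, and its charge $q\ne0$ is fixed but arbitrary. The following assumption on the form factor $\varphi$ and the potential $v$ is in force throughout.

\begin{hypo}\label{h1}
The function $\varphi\in C_0^\infty(\R^3;\R)$ is radial and $\int\varphi=1$. The function $v$ is real and radial, $|v(x)|\le C/|x|$, and $v(x)=(4\pi|x|)^{-1}$ outside a compact set.
\end{hypo}

Both the Coulomb potential and its smeared version $\varphi*\varphi*(4\pi|x|)^{-1}$ are allowed. Let $\mathcal F$ be the photon Fock space, $|0\ra$ its vacuum and $H_f=\mathrm d\Gamma(|k|)$. With $\hat\varphi(k)=\int e^{-ik\cdot x}\varphi(x)dx$ and $g=(2\pi)^{-3/2}(2|k|)^{-1/2}\hat\varphi$, the vector potential is
\[
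A(x)=\sum_{\nu=1,2}\int g(k)\varepsilon_\nu(k)\big(e^{ik\cdot x}a_\nu(k)+e^{-ik\cdot x}a_\nu^*(k)\big)dk .
\]
The Hamiltonian of the atom, on $L^2(\R^3)\otimes\mathcal F$, is
\[
H_\at=\tfrac12\varpi^2+V+H_f,\qquad \varpi=p-qA(x),\qquad V=-q^2v(x).
\]
All Hamiltonians are defined by their closed quadratic forms. For every $q$, the operator $H_\at$ has a ground state $\Psi$, and its energy satisfies the binding inequality \cite{GLL}
\begin{equation}\label{bind}
E_\at<\inf\spec(\tfrac12\varpi^2+H_f).
\end{equation}
The ground state is unique \cite{Hi2}, \cite[Chapter 7]{LHB}.

Let $\rho^e$ and $\rho^m$ be the spectral measures of $H_\at-E_\at$ in the vectors $qx_3\Psi$ and $\frac q2(x\times\varpi)_3\Psi$. The electric and magnetic polarizabilities are
\[
\alpha_E=\int\frac2\lambda\,d\rho^e(\lambda),\qquad
\alpha_M=\int\frac2\lambda\,d\rho^m(\lambda)-\frac{q^2}4\la\Psi,(x_1^2+x_2^2)\Psi\ra .
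\]
They are the coefficients of the quadratic Stark and Zeeman effects.

\subsubsection{The atom near a conductor}
Write $\B_\ell$ for the open ball of radius $\ell$ centered at $0$. Let $\Omega\subset\R^3$ be any open set containing $\B_1$. The nucleus is at $0$, and the conductor fills the complement of $\Omega_R=R\Omega$. We do not model the contact of the electron with the conductor. Instead we fix any $\theta\in(0,1)$ and impose a Dirichlet condition on $\partial\B_{\theta R}$.

Let $\Theta$ be the operator on $L^2(\Omega_R;\mathbb C^3)$ whose form is the closure of $\|\curl\ba\|^2$ on $C_0^\infty(\Omega_R)$. The one-photon space is $\mathfrak h=(\ker\Theta)^\perp$, and powers of $\Theta$ are set equal to zero on $\ker\Theta$. Put $\Phi(f)=(a(f)+a^*(f))/\sqrt2$ and $\varphi_x=\varphi(\cdot-x)$, and let $n_1,n_2,n_3$ be the standard basis of $\R^3$. Define
\[
\fp_x=q\int_0^1x\,\varphi_{sx}\,ds,\qquad
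\fm_{x,j}=q\curl\int_0^1s\,(x\times n_j)\varphi_{sx}\,ds=q\varphi_xn_j-\partial_{x_j}\fp_x .
\]
For large $R$, the Hamiltonian on $L^2(\B_{\theta R})\otimes\Gamma(\mathfrak h)$ is
\[
H_\Omega(R)=\frac12\sum_{j=1}^3\big(p_j-\Phi(\Theta^{-1/4}\fm_{x,j})\big)^2+\Phi(i\Theta^{1/4}\fp_x)+\frac12\|\fp_x^\perp\|^2+V+\mathrm d\Gamma(\Theta^{1/2}).
\]
The symbols $\perp$ and $\parallel$ denote transverse and longitudinal parts in $\R^3$. Let $E_\Omega(R)=\inf\spec H_\Omega(R)$.

This is the Pauli--Fierz Hamiltonian in the multipolar gauge of Power and Zienau \cite{PZ}. It is defined for every $\Omega$, because $\|\Theta^{-1/2}\curl w\|\le\|w\|$ for $w\in C_0^\infty(\Omega_R)$. When the Coulomb gauge is also defined, as for a half-space, $H_\Omega(R)$ is unitarily equivalent to the minimally coupled Hamiltonian with image potential; see the proof of Lemma \ref{FKO}.

The shape of the conductor enters the result through two numbers. Let $\cZ(\Omega)$ be the closure in $L^2(\R^4;\R^6)$ of the fields
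\[
F=(F^e,F^m)=(-\partial_t\ba,\curl\ba),\qquad \ba\in C_0^\infty(\R\times\Omega;\R^3),
\]
and let $\cN(\Omega)=\cZ(\R^3)\ominus\cZ(\Omega)$. Elements of $\cN(\Omega)$ are harmonic in $\R\times\Omega$; see Section \ref{S32}. For an orthonormal basis $(F_n)$ of $\cN(\Omega)$, we set
\[
\kappa_E(\Omega)=\sum_n|F_n^e(0,0)|^2,\qquad \kappa_M(\Omega)=\sum_n|F_n^m(0,0)|^2 .
\]
These sums are finite and do not depend on the basis. They are the renormalized vacuum expectations of $\mathbf E^2$ and $-\mathbf B^2$ at the nucleus, for $R=1$.

\subsubsection{Two atoms}
With nuclei at $0$ and $\br=Rn_3$, the Hamiltonian on $L^2(\R^6)\otimes\mathcal F$ is
\[
H(R)=\sum_{j=1,2}\Big(\tfrac12\big(p_j-qA(x_j)\big)^2+V(x_j)+V(x_j-\br)\Big)+q^2v(x_1-x_2)+q^2v(\br)+H_f .
\]
Let $E(R)=\inf\spec H(R)$. Deleting the terms that contain $\br$ gives the Hamiltonian $H_-$ of the negative ion. We set $E_-=\inf\spec H_-$.

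\subsection{Main results}

The first theorem shows that the polarizabilities exist.

\begin{theo}[Local decay in imaginary time]\label{T1}
For every $q\neq0$ there is $C$ such that $\rho^e([0,\lambda])+\rho^m([0,\lambda])\le C\lambda^{10/9}$ for all $\lambda>0$. The polarizabilities are finite, and $\alpha_M\le0<\alpha_E$.
\end{theo}

Equivalently, the corresponding correlation functions are $O(t^{-10/9})$ in imaginary time. We have not optimized the exponent; it only has to exceed $1$.

\begin{theo}[Atom and conductor]\label{T2}
For every $q\ne0$, every open set $\Omega\supset\B_1$ and every $\theta\in(0,1)$,
\[
\lim_{R\to\infty}R^4\big(E_\Omega(R)-E_\at\big)=-\frac12\big(\kappa_E(\Omega)\alpha_E-\kappa_M(\Omega)\alpha_M\big).
\]
The limit is strictly negative if the conductor has an interior point. For the half-space $\Omega=\{x_3>-1\}$ it equals $-3(\alpha_E-\alpha_M)/(32\pi^2)$.
\end{theo}

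For two atoms we have to exclude ionic configurations.

\begin{hypo}\label{h2}
$E_->2E_\at$.
\end{hypo}

The next theorem is false if $E_-<2E_\at$. Appendix \ref{AB} proves this and verifies Hypothesis \ref{h2} in two regimes, one of which is that of large $|q|$.

\begin{theo}[Two atoms]\label{T3}
For every $q\ne0$ such that Hypothesis \ref{h2} holds,
\[
\lim_{R\to\infty}R^7\big(E(R)-2E_\at\big)=-\frac{23(\alpha_E^2+\alpha_M^2)-14\,\alpha_E\alpha_M}{64\pi^3}.
\]
The same holds if $H(R)$ is restricted to functions that are symmetric, or antisymmetric, in $x_1$ and $x_2$.
\end{theo}

The electric terms in Theorem \ref{T3} and in the formula for the wall are those of \cite{CP}. The magnetic terms go back to Boyer \cite{Bo} and to Feinberg and Sucher \cite{FS}. Without the radiation field, rigorous results on the $R^{-6}$ law are found in \cite{MoS,LT,AS}, and on the $R^{-3}$ law in \cite{ABH}.

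With the radiation field, the closest work is that of Miyao and Spohn \cite{MS1,MS2}. They express $E(R)-2E_\at$ as an integral over two independent dressed atoms, and we adopt this starting point. They compute the second cumulant and argue that the result holds for every charge, assuming that the higher cumulants are negligible. Koppen \cite{Ko} studied individual terms of the perturbation series in the dipole approximation. Miyao \cite{Mi} proved the $R^{-7}$ law in the dipole approximation with harmonic potentials, where the Hamiltonian can be diagonalized. Olivieri \cite{Ol} treated the plane wall in an approximate Pauli--Fierz model.

Our infrared analysis follows the scheme of \cite{BFG}, which builds on \cite{Pi,BFP,FGS,BF}. There the Hamiltonian is compared, at each energy scale $\sigma$, with a cutoff Hamiltonian having a gap of order $\sigma$. The comparison gains a power of $\sigma$, and summing over the scales gives a decay estimate that is uniform in the energy. Since we work in imaginary time, we need no Mourre estimate. Two other changes are required. The gap is obtained in \cite{BFG} by an induction that uses small coupling; we obtain it from the compactness argument of \cite{GLL}. Moreover, one comparison does not give integrable decay. We therefore compare the energy $\lambda$ with the cutoff $\lambda^{2/3}$, and we feed the resulting bound back into the argument.

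The second part of the proof avoids cumulants. Uniform local decay gives sub-Gaussian bounds on the polarization of the atom. These allow us to discard, by H\"older's inequality, the higher multipoles, the softest photons and the large fields. The remaining fields are weaker than the gap, and the atom responds to them like a Gaussian process. For the conductor, the change of the action is the squared norm of an orthogonal projection, so no estimate near the boundary is needed.

Below, $C$ may depend on $q$, $\varphi$, $v$ and $\theta$, but not on $R$, $T$ or the cutoffs $\sigma,\tau,\ell$.

\section{Functional integrals}\label{S3}

\subsection{The atom in a classical field}

For $\sigma\ge0$, let $\mathcal F_\sigma$ be the Fock space of photons with $|k|\ge\sigma$. Let $A_\sigma$ be the corresponding part of $A$, and $\varpi_\sigma=p-qA_\sigma$. On $L^2(\B_\ell)\otimes\mathcal F_\sigma$, with a Dirichlet condition, we define
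\[
K_{\sigma,\ell}=\tfrac12\varpi_\sigma^2+V+H_f,\qquad E_{\sigma,\ell}=\inf\spec K_{\sigma,\ell},\qquad L_{\sigma,\ell}=K_{\sigma,\ell}-E_{\sigma,\ell}.
\]
Indices are dropped when they are clear.

Let $\ell<\infty$. We give $H^3(\B_\ell;\R^6)$ the norm $\|F\|^2=\sum_{n\le3}\ell^{2n-3}\|\nabla^nF\|_{L^2}^2$, so that $\sup|F|+\ell\sup|\nabla F|\le C\|F\|$. For $F=(F^e,F^m)$, set
\begin{gather*}
U_F(x)=q\int_0^1x\cdot F^e(sx)\,ds,\qquad b_F(x)=q\int_0^1sF^m(sx)\times x\,ds,\\
K(F)=\tfrac12(\varpi_\sigma-ib_F)^2+V-U_F+H_f .
\end{gather*}
The real part of the form of $K(F)$ is $K-U_F-\frac12|b_F|^2$.

Let $\mathbb P$ be the Wiener measure on paths $(x_t)_{0\le t\le T}$, with $x_0$ distributed by Lebesgue measure, restricted to the paths that stay in $\B_\ell$. For $F\in\cK_\ell:=L^2([0,T];H^3(\B_\ell;\R^6))$, we put
\[
X(F)=\int_0^TU_{F(t)}(x_t)\,dt+\int_0^Tb_{F(t)}(x_t)\circ dx_t ,
\]
where the last integral means $\int b\cdot dx+\frac12\int\dv b\,dt$. The map $X:\cK_\ell\to L^2(\mathbb P)$ is linear and continuous. If $B$ is a Hilbert--Schmidt operator and $(f_n)$ is an orthonormal basis of its target space, we write $BX=\sum_nX(B^*f_n)f_n$. The same notation is used for other random linear functionals.

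We close each path into a space-time loop by adding the segments $[0,x_0]$ at time $0$ and $[x_T,0]$ at time $T$, and the world line of the nucleus. It\^o's formula for $\int_0^1x_t\cdot\ba(t,sx_t)ds$ gives Stokes' formula
\begin{equation}\label{stokes}
q\oint\ba\cdot dx=X(-\partial_t\ba,\curl\ba).
\end{equation}
Define $\hat P(\omega,k),\hat M(\omega,k)\in\mathbb C^3$ by $X\big(e^{-i\omega t-ik\cdot z}(c,c')\big)=c\cdot\hat P+c'\cdot\hat M$. By \eqref{stokes}, the current of the loop has Fourier transform $i(\omega\hat P+k\times\hat M)$. Its action is
\[
S_\sigma=\frac12\int_{|k|\ge\sigma}\frac{d\omega\,dk}{(2\pi)^4}\,\hat\varphi(k)^2\,\frac{|\omega\hat P^\perp+k\times\hat M|^2}{\omega^2+k^2}.
\]

We use two known facts about minimally coupled Hamiltonians with one or several electrons \cite{Hi1,Hi2,LHB}; see \cite{Ma} for Dirichlet conditions and general dispersion relations. First, for real $f$ and $h$, the expectation of the semigroup in the vector $f(x)e^{i\Phi(h_x)}|0\ra$ is
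\[
\int d\mathbb P\,f(x_0)f(x_T)e^{-\int V}\Big\la\exp\Big(-i\Phi_0(h_{x_0})-iq\int_0^TA(t,x_t)\circ dx_t+i\Phi_T(h_{x_T})\Big)\Big\ra .
\]
The bracket is the expectation for the Gaussian Euclidean field. A classical vector potential may be added to $A$. Second, in the absence of such a potential, the semigroup preserves positivity in the representation where the electric field is diagonal.

Take $u=\exp(iq\int_0^1x\cdot A_\sigma(sx)ds)\,1\otimes|0\ra$. Then the phase above is $-iq\oint A$. If $F$ takes the values $F_1,\dots,F_n$ on successive intervals of lengths $t_1,\dots,t_n$, we obtain
\begin{equation}\label{FK}
\la u,e^{-t_1K(F_1)}\cdots e^{-t_nK(F_n)}u\ra=\int d\mathbb P\,\exp\Big(-\int_0^TV(x_t)dt-S_\sigma+X(F)\Big).
\end{equation}
For imaginary $F^m$ this is the quoted formula, and the general case follows by analytic continuation.

The vector $u$ is strictly positive in the above representation. Hence the vectors $w$ with $|w|\le nu$ for some $n$ are dense. They satisfy $\la w,e^{-TK}w\ra\le n^2\la u,e^{-TK}u\ra$, so that
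\begin{equation}\label{energy}
E_{\sigma,\ell}=-\lim_{T\to\infty}T^{-1}\log\la u,e^{-TK}u\ra .
\end{equation}
The same argument applies to the other Dirichlet Hamiltonians below. By \eqref{FK} and \eqref{energy}, $E_{\sigma,\ell}$ is non-increasing in $\sigma$.

\subsection{The conductor}\label{S32}

A field $F\in\cN(\Omega_R)$ satisfies $\dv F^m=0$ and $\partial_tF^m+\curl F^e=0$. By orthogonality to $\cZ(\Omega_R)$, it also satisfies $\partial_tF^e+\curl F^m=0$ in $\R\times\Omega_R$. There $\dv F^e$ is independent of $t$, so it vanishes, because $F\in L^2(\R^4)$. Hence $F$ is harmonic in $\R\times\Omega_R$. For $|z|\le(1+\theta)R/2$ and $n\le3$, the mean value property gives
\begin{equation}\label{mean}
|\nabla^nF(t,z)|^2\le CR^{-4-2n}\int_{|s-t|<R}\|F(s,\cdot)\|_{L^2(\R^3)}^2\,ds .
\end{equation}
For $\ell\le\theta R$, define $B:\cN(\Omega_R)\to\cK_\ell$ by restricting the spatial convolution $\varphi*F$ to $[0,T]\times\B_\ell$. Integration of \eqref{mean} in $t$ bounds the norm of $B$. Since \eqref{mean} bounds each evaluation functional, it also bounds the Hilbert--Schmidt norm:
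\begin{equation}\label{Bnorm}
\|B\|^2\le CR^{-3},\qquad\|B\|_\HS^2\le CTR^{-4}.
\end{equation}

\begin{lem}\label{FKO}
Let $H_{\Omega,\ell}$ be the Dirichlet restriction of $H_\Omega(R)$ to $\B_\ell$, and let $V'$ be a bounded potential. Then
\[
\inf\spec(H_{\Omega,\ell}+V')=-\lim_{T\to\infty}\frac1T\log\int d\mathbb P\,\exp\Big(-\int_0^T(V+V')\,dt-S_0+\tfrac12\|B^*X\|^2\Big).
\]
\end{lem}

\begin{proof}
Insert $\chi_\epsilon=\one_{(\epsilon,\infty)}(\Theta)$ in both field operators of $H_{\Omega,\ell}$. As $\epsilon\to0$, the forms converge in norm, so the semigroups converge. The unitary $\exp(i\Phi(\Theta^{-1/4}\chi_\epsilon\fp_x))$ preserves positivity and maps $1\otimes|0\ra$ to the analogue of $u$. It transforms the regularized operator into the minimally coupled one, with vector potential $\Phi(\Theta^{-1/4}\chi_\epsilon\varphi_xn_j)$ and additional potential
\[
\tfrac12\|(1-\chi_\epsilon)\fp_x\|^2-\tfrac12\|\fp_x^\parallel\|^2 .
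\]
We apply the Feynman--Kac formula and let $\epsilon\to0$ by dominated convergence.

Let $J$ be the current of the loop, smeared with $\varphi$. It is the sum of $\partial_t(\one_{[0,T]}\fp_{x_t})$ and a curl, and the curl is orthogonal to $\ker\Theta$. Therefore the limiting formula is \eqref{FK} with $F=0$, with $V+V'$ in place of $V$, and with $S_0$ replaced by
\[
S_\Omega=\tfrac12\la J,(\Theta-\partial_t^2)^{-1}J\ra-\tfrac12\int_0^T\|\fp_{x_t}^\parallel\|^2dt .
\]
For $\Omega=\R^3$ this equals $S_0$. The scalar product is the squared norm of the functional $(-\partial_t\ba,\curl\ba)\mapsto\la J,\ba\ra$ on $\cZ(\Omega_R)$. By \eqref{stokes}, this functional is $F\mapsto X(\varphi*F)$. Pythagoras' theorem gives $S_0-S_\Omega=\frac12\|B^*X\|^2$. Positivity of the semigroup survives the limit, so we conclude as in \eqref{energy}.
\end{proof}

\section{Low-energy decomposition and uniform local decay}\label{S4}

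Let $\|\psi\|_1^2=\|p\psi\|^2+\|H_f^{1/2}\psi\|^2+\|\psi\|^2$. This norm is equivalent to the form norm of $K_{\sigma,\ell}$, uniformly in $\sigma$ and $\ell$. We view $L^2(\B_\ell)\otimes\mathcal F_\sigma$ as a subspace of $L^2(\R^3)\otimes\mathcal F$. Since
\begin{equation}\label{Aconv}
\|(A-A_\sigma)\psi\|\le C\sigma^{1/2}\|\psi\|_1,
\end{equation}
we have $E_{\sigma,\ell}\to E_\at$ as $\sigma\to0$ and $\ell\to\infty$.

\subsection{Localization of the electrons}

We need a uniform version of the decay estimate of \cite{Gr}.

\begin{lem}\label{loc}
Let $\mathbf H$ be one of our Hamiltonians and $\mathbf E=\inf\spec\mathbf H$. Let $d\ge0$ be a Lipschitz function of the electron positions with $|\nabla d|\le1$. Suppose that, for some $c,r_0,\lambda_0>0$,
\[
\mathbf H^+:=\mathbf H+c\one_{\{d\le r_0\}}\ge\mathbf E+3\lambda_0 .
\]
Set $\Pi=\one_{[0,\lambda_0]}(\mathbf H-\mathbf E)$ and $\delta_0=\sqrt{2\lambda_0}$. Then $\|e^{\delta_0d}\Pi\|\le C$. For large $\ell$, the Dirichlet restriction to $\{d<\ell\}$ raises $\mathbf E$ by at most $Ce^{-2\delta_0\ell}$. The constants depend only on $c,r_0,\lambda_0$.
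\end{lem}

\begin{proof}
Duhamel's formula gives
\[
\Pi=\int_0^\infty e^{-t(\mathbf H^+-\mathbf E)}\,c\one_{\{d\le r_0\}}\,e^{t(\mathbf H-\mathbf E)}\Pi\,dt .
\]
For $f=\delta_0\min(d,n)$, the real part of $e^f(\mathbf H^+-\mathbf E)e^{-f}$ is at least $2\lambda_0$. Hence $\|e^f\Pi\|\le ce^{\delta_0r_0}/\lambda_0$, and we let $n\to\infty$. For the second claim we use
\begin{equation}\label{IMS}
\la\chi\psi,(\mathbf H-\mathbf E)\chi\psi\ra=\mathrm{Re}\la\chi^2\psi,(\mathbf H-\mathbf E)\psi\ra+\tfrac12\big\||\nabla\chi|\psi\big\|^2 .
\end{equation}
Take $\chi=1$ on $\{d\le\ell-2\}$ and $\chi=0$ on $\{d\ge\ell-1\}$. Take $\psi$ of unit norm in $\Ran\one_{[0,\epsilon]}(\mathbf H-\mathbf E)$, and let $\epsilon\to0$.
\end{proof}

By \eqref{bind}, \eqref{Aconv} and the IMS localization formula, the lemma applies to $K_{\sigma,\ell}$ with $d=|x|$. The constants $c,r_0,\lambda_0$ can be taken independent of $0\le\sigma\le\sigma_0$ and $\ell_0\le\ell\le\infty$, for suitable $\sigma_0\le\min(\lambda_0,1/64)$ and $\ell_0$. Using \eqref{IMS} again, we get
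\begin{gather}
\|\la x\ra^n\psi\|_1\le C_n\|\psi\|\quad\text{for }\psi\in\Ran\one_{[0,\lambda_0]}(L_{\sigma,\ell}),\label{weight}\\
0\le E_{0,\ell}-E_\at\le Ce^{-2\delta_0\ell}.\label{Edir}
\end{gather}

\subsection{The spectral gap}

\begin{prop}[Spectral gap]\label{gap}
One can choose $\sigma_0$ and $\ell_0$ so that, for $0<\sigma\le\sigma_0$ and $\ell_0\le\ell<\infty$, the range of $\one_{[0,\sigma/2]}(L_{\sigma,\ell})$ is spanned by a normalized ground state $\Psi_{\sigma,\ell}$. With a suitable phase, $\Psi_{\sigma,\ell}\to\Psi$ as $\sigma\to0$ and $\ell\to\infty$.
\end{prop}

\begin{proof}
Let $\psi$ be a unit vector in this range, which is not $\{0\}$. We omit the polarization index and set $\tilde a(k)=a(k)-iqg(k)\,\varepsilon\cdot x$. Since $\varepsilon\cdot\varpi_\sigma=i[K,\varepsilon\cdot x]$, the pull-through formula reads
\[
\tilde a(k)L=(L+|k|)\tilde a(k)+\mathcal G(k),\qquad
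\mathcal G(k)=qg(k)\big(i|k|\,\varepsilon\cdot x-(e^{-ik\cdot x}-1)\,\varepsilon\cdot\varpi_\sigma\big).
\]
For almost every $k$ with $|k|\ge\sigma$, it follows that
\[
\tilde a(k)\psi=-\int_0^\infty e^{-t(L+|k|)}\mathcal G(k)e^{tL}\psi\,dt .
\]
The boundary term at $t=\infty$ vanishes in $L^2(dk)$, because $\|e^{tL}\psi\|_1\le Ce^{t\sigma/2}$. By \eqref{weight}, $\|\mathcal G(k)e^{tL}\psi\|\le C|k||g(k)|e^{t\sigma/2}$. Hence
\[
\|a(k)\psi\|\le C|g(k)| .
\]
Choose $\varepsilon$ smooth away from the $k_3$-axis. The integral formula also shows that $k\mapsto a(k)\psi$ is Lipschitz on each closed ball disjoint from this axis, uniformly for small $\sigma$.

Now let $\sigma_n\to0$ and $\ell_n\to\infty$, and let $\psi_n$ be such vectors. As $g\in L^2$, their photon numbers are bounded. Their photon momenta are tight, with uniformly small weight near the axis. The Lipschitz bound makes each $m$-photon component equicontinuous under translations in the momenta. The bound \eqref{weight} gives tightness and equicontinuity in $x$. By the Kolmogorov--Riesz theorem, $(\psi_n)$ is relatively compact.

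By \eqref{Aconv}, the expectation of $H_\at$ in $\psi_n$ tends to $E_\at$, so every limit point is a ground state of $H_\at$. If the range had dimension at least $2$ along such a sequence, $H_\at$ would have two orthonormal ground states. This proves both claims.
\end{proof}

In the rest of this section $\ell_0\le\ell<\infty$, and we omit the index $\ell$. The group $O(3)$ commutes with $K_\sigma$, so expectations in $\Psi_\sigma$ are $O(3)$-invariant.

\subsection{Comparison of two scales}

Let $0\le\sigma<\tau\le\sigma_0$, and let $\check H$ be the free energy of the photons with $\sigma\le|k|<\tau$. We set
\[
A^s=A_\sigma-A_\tau,\qquad \tilde A=A^s(x)-A^s(0),\qquad \cU=e^{-iqx\cdot A^s(0)} .
\]

\begin{lem}\label{scales}
We have $\cU\varpi_\sigma\cU^*=\varpi_\tau-q\tilde A$ and $\cU K_\sigma\cU^*=K_\tau+\check H+H'$, where
\begin{gather}
\|\tilde A\psi\|\le C\tau^{3/2}\|\la x\ra\psi\|_1,\qquad|\la\xi,H'\psi\ra|\le C\tau^{3/2}\|\xi\|_1\|\la x\ra^2\psi\|_1,\label{sa}\\
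\check H+H'\ge-C\ell^2\tau^3(L_\tau+1).\label{sb}
\end{gather}
Moreover,
\begin{equation}\label{sc}
0\le E_\sigma-E_\tau\le C\tau^3 .
\end{equation}
\end{lem}

\begin{proof}
A direct computation gives
\[
H'=-q\tilde A\cdot\varpi_\tau+\tfrac{q^2}2\tilde A^2+a(w)+a^*(w)+c_{\sigma,\tau}|x|^2 ,
\]
with $w=iq|k|g\,\varepsilon\cdot x\,\one_{\sigma\le|k|<\tau}$ and $0\le c_{\sigma,\tau}\le C\tau^3$. Both $w$ and the coupling function $\tilde w$ of $\tilde A$ are supported in $|k|\le\tau$ and bounded by $C|x||k|^{1/2}$. Therefore
\[
\|a(w)\psi\|\le C\tau^{3/2}\||x|\check H^{1/2}\psi\|,\qquad\|a^*(w)\psi\|\le C\tau^{3/2}\||x|(\check H+1)^{1/2}\psi\|,
\]
and likewise for $\tilde w$. This proves \eqref{sa}.

For \eqref{sb}, drop the two non-negative terms of $H'$. Since $\dv_x\tilde w=0$, the other terms have expectation
\[
2\mathrm{Re}\big(\la\psi,a(w)\psi\ra-q\la\varpi_\tau\psi,a(\tilde w)\psi\ra\big)\ge-C\ell\tau^{3/2}\|(L_\tau+1)^{1/2}\psi\|\,\|\check H^{1/2}\psi\| ,
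\]
and \eqref{sb} follows. The lower bound in \eqref{sc} was noted after \eqref{energy}. The upper bound follows from the trial state $\Psi_\tau\otimes|0\ra$ and \eqref{weight}.
\end{proof}

\subsection{Uniform local decay}

\begin{theo}\label{decay}
Let $O_\sigma=U(x)+n\cdot(x\times\varpi_\sigma)$, where $|n|\le1$, $U$ is real, $|U|\le\la x\ra$, and $U$ has zero mean on every sphere centered at $0$. Then, for $0<\sigma\le\sigma_0$ and $\lambda>0$,
\begin{equation}\label{dec}
\|\one_{[0,\lambda]}(L_\sigma)O_\sigma\Psi_\sigma\|\le C\lambda^{5/9},\qquad\|L_\sigma^{-1/2}O_\sigma\Psi_\sigma\|\le C .
\end{equation}
\end{theo}

\begin{proof}
By symmetry, $\la\Psi_\sigma,O_\sigma\Psi_\sigma\ra=0$ for every $\sigma$. The second bound follows from the first by summing over dyadic energy intervals.

Assume that the first bound holds for all $\sigma$, with an exponent $s\in[0,1)$ in place of $5/9$. This is true for $s=0$, by \eqref{weight}. Summing over dyadic intervals above the gap, we get
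\begin{equation}\label{ind}
\|L_\tau^{-1}(L_\tau+1)^{1/2}O_\tau\Psi_\tau\|\le C\tau^{s-1},\qquad0<\tau\le\sigma_0 .
\end{equation}
We shall improve the exponent. It suffices to consider $\lambda$ so small that $\tau:=\lambda^{2/3}\le\sigma_0$. If $\tau\le\sigma$, then $\lambda<\sigma/2$ and the quantity to be estimated is zero. So let $\sigma<\tau$.

Let $\psi\in\Ran\one_{[0,\lambda]}(L_\sigma)$ be a unit vector. By \eqref{weight}, $\|\la x\ra^n\cU\psi\|_1\le C_n$. In the sense of forms,
\[
(L_\tau+\check H)\cU\psi=\cU L_\sigma\psi+(E_\sigma-E_\tau)\cU\psi-H'\cU\psi .
\]
The operators $L_\tau$ and $\check H$ commute and are non-negative. Since $\tau^{3/2}=\lambda$, Lemma \ref{scales} gives
\begin{equation}\label{key}
\|L_\tau(L_\tau+1)^{-1/2}\cU\psi\|\le\|(L_\tau+\check H)(L_\tau+\check H+1)^{-1/2}\cU\psi\|\le C\lambda .
\end{equation}
Write $\cU\psi=\Psi_\tau\otimes\chi+\xi$, with $\xi$ orthogonal to $\Ran(|\Psi_\tau\ra\la\Psi_\tau|\otimes1)$. By \eqref{key} and the gap,
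\[
\|(L_\tau+1)^{1/2}\xi\|\le C\lambda/\tau=C\lambda^{1/3},\qquad\|\la x\ra\xi\|\le\|\xi\|^{3/4}\|\la x\ra^4\xi\|^{1/4}\le C\lambda^{1/4}.
\]
The same bounds hold for the decomposition $\cU\Psi_\sigma=\Psi_\tau\otimes\chi'+\xi'$. By \eqref{sa},
\[
\la\psi,O_\sigma\Psi_\sigma\ra=\la\xi,O_\tau\Psi_\tau\otimes\chi'\ra+\la O_\tau\Psi_\tau\otimes\chi,\xi'\ra+\la\xi,O_\tau\xi'\ra+O(\lambda).
\]
The first two terms are at most $C\lambda\tau^{s-1}=C\lambda^{(1+2s)/3}$, by \eqref{ind} and \eqref{key}. The third is at most $C\|\la x\ra\xi\|\,\|(L_\tau+1)^{1/2}\xi'\|\le C\lambda^{7/12}$. Thus $s$ can be replaced by $\min\big((1+2s)/3,7/12\big)$. Starting from $s=0$, we obtain $1/3$ and then $5/9$.
\end{proof}

A first consequence is a quadratic lower bound for the Stark effect, valid for fields of any strength.

\begin{coro}\label{stark}
Let $U$ be real and bounded, with zero mean on every sphere centered at $0$. Then $L_\sigma-U\ge-C\ell^2\|U\|_\infty^2$ for $0<\sigma\le\sigma_0$.
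\end{coro}

\begin{proof}
Set $m=\|U\|_\infty$. Let $\tau\in(0,\sigma_0]$ satisfy $m\le\tau/8$, and let $\psi=z\Psi_\tau+\xi$ with $\xi\perp\Psi_\tau$. By \eqref{dec} and the gap,
\[
\la\psi,U\psi\ra\le Cm|z|\,\|L_\tau^{1/2}\xi\|+\tfrac14\|L_\tau^{1/2}\xi\|^2 .
\]
Hence $\frac12L_\tau-U\ge-Cm^2$. If $m^{2/3}\le\sigma$, we apply this with $\tau=\sigma$. If $m^{2/3}>\sigma$ and $\ell m$ is sufficiently small, we take $\tau=m^{2/3}$. Then \eqref{sb} and \eqref{sc} give
\[
\cU(L_\sigma-U)\cU^*\ge\tfrac12L_\tau-U-C\ell^2\tau^3\ge-C\ell^2m^2 .
\]
In the remaining case $\ell m$ is bounded from below, and $-U\ge-m\ge-C\ell m^2$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

Define $\rho^e_{\sigma,\ell}$ and $\rho^m_{\sigma,\ell}$ as in Section \ref{S2}, using $L_{\sigma,\ell}$, $\varpi_\sigma$ and $\Psi_{\sigma,\ell}$. Let $\Sigma(\omega)=\diag(\alpha(\omega)1_3,\beta(\omega)1_3)$, where
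\[
\alpha(\omega)=\int\frac{2\lambda\,d\rho^e_{\sigma,\ell}(\lambda)}{\lambda^2+\omega^2},\qquad
\beta(\omega)=\frac{q^2}4\la\Psi_{\sigma,\ell},(x_1^2+x_2^2)\Psi_{\sigma,\ell}\ra-\int\frac{2\lambda\,d\rho^m_{\sigma,\ell}(\lambda)}{\lambda^2+\omega^2}.
\]
Theorem \ref{T1} is proved together with the following statement.

\begin{prop}\label{susc}
We have $0\le\Sigma(\omega)\le C$. Moreover, $\Sigma(\omega)\to\diag(\alpha_E1_3,-\alpha_M1_3)$ as $(\omega,\sigma,1/\ell)\to0$.
\end{prop}

\begin{proof}
The upper bound follows from \eqref{dec} and \eqref{weight}. In a constant magnetic field of small strength $h$, the ground state energy of $K$ becomes $E_{\sigma,\ell}+\frac12\beta(0)h^2+O(h^3)$, by regular perturbation theory. This energy is at least $E_{\sigma,\ell}$, by the diamagnetic inequality contained in the Feynman--Kac formula. Hence $\beta(\omega)\ge\beta(0)\ge0$.

The convergence $\Psi_{\sigma,\ell}\to\Psi$ holds in $\|\cdot\|_1$, because the energies converge. By \eqref{weight}, it holds with polynomial weights as well. The resolvents of $\frac12\varpi_\sigma^2+V+H_f$ on $L^2(\B_\ell)\otimes\mathcal F$, extended by zero, converge strongly to that of $H_\at$. This follows from \eqref{Aconv} and from monotone convergence of forms in $\ell$. Therefore $\rho^e_{\sigma,\ell}\to\rho^e$ and $\rho^m_{\sigma,\ell}\to\rho^m$ weakly.

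By \eqref{dec}, all these measures give mass at most $C\lambda^{10/9}$ to $[0,\lambda]$, and so do their limits. In particular $1/\lambda$ is uniformly integrable, which gives the convergence of $\Sigma$. Finally, $-\alpha_M=\lim\beta(0)\ge0$, and $\alpha_E>0$ because $x_3\Psi\ne0$.
\end{proof}

\section{Gaussian approximation}\label{S5}

We take $\gamma=3/2$ for the conductor and $\gamma=3$ for two atoms, so that the expected energy is of order $R^{-2\gamma-1}$. For large $R$, we choose
\[
\ell=(\log R)^2,\qquad\sigma=R^{-\gamma+1/8},\qquad\eta=R^{-\gamma+1/16}.
\]
Since $\sigma^3\le R^{-2\gamma-1-1/8}$, the bounds \eqref{Edir} and \eqref{sc} give
\begin{equation}\label{Eref}
E_{\sigma,\ell}=E_\at+o(R^{-2\gamma-1}).
\end{equation}
We write $f\lesssim f'$ if $f\le C\ell^Cf'$. The symbol $c_R$ denotes a constant that may depend on $R$ but not on $T$. The time $T$ is an integer, and it tends to infinity before $R$ does.

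From now on, paths are distributed according to the probability measure proportional to $e^{-\int V-S_\sigma}d\mathbb P$. The symbol $\E$ denotes the expectation over all random variables present. We write $\Psi$ for $\Psi_{\sigma,\ell}$. By \eqref{energy} and the gap, $\la u,\Psi\ra\ne0$.

\subsection{Exponential moments}

Let $\cK$ be the subspace of $\cK_\ell$ defined by $\dv F^e=0$. It contains $L^2([0,T];\R^6)$, viewed as the fields that are constant in space. A random linear functional $Z$ on a real Hilbert space is called \emph{sub-Gaussian} if
\[
\E e^{Z(f)}\le c_R\,e^{M\|f\|^2}\quad\text{for all }f,\text{ with }M\lesssim1 .
\]

\begin{prop}\label{subg}
The functional $X$ is sub-Gaussian on $\cK$.
\end{prop}

\begin{proof}
If $\dv F^e=0$, then $U_F$ has zero mean on spheres, by the divergence theorem. Corollary \ref{stark} gives $\mathrm{Re}\,K(F)\ge E_{\sigma,\ell}-C\ell^4\|F\|^2$. For step functions, the claim follows from \eqref{FK} and $\la u,e^{-TL}u\ra\ge|\la u,\Psi\ra|^2$. Fatou's lemma extends it to $\cK$.
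\end{proof}

If $Z$ is sub-Gaussian and $B$ is a Hilbert--Schmidt operator with $8M\|B\|^2\le1$, then
\begin{equation}\label{quad}
\E e^{\|BZ\|^2}\le c_R\,e^{4M\|B\|_\HS^2}.
\end{equation}
Indeed, following \cite{HKZ}, let $\zeta$ be an independent standard Gaussian functional. The left side equals
\[
\E e^{\sqrt2Z(B^*\zeta)}\le c_R\E e^{2M\|B^*\zeta\|^2}=c_R\det(1-4MB^*B)^{-1/2}.
\]

Consider a family of random variables $\mathsf A=\mathsf A_{R,T}$. We say that it has \emph{pressure} $\mathsf p$ if, for each fixed $\lambda\in\R$, the upper and lower limits of $T^{-1}\log\E e^{\lambda\mathsf A}$ as $T\to\infty$ are both $(\mathsf p\lambda^2+o(1))R^{-2\gamma-1}$. We call it \emph{negligible} if the upper limit is at most $o(R^{-2\gamma-1})$ for every real $\lambda=\lambda(R)$ with $|\lambda|\lesssim1$. Sums of negligible families are negligible, by the Cauchy--Schwarz inequality.

\begin{lem}\label{negl}
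(i) If $\mathsf A$ has pressure $\mathsf p$ and $\mathsf N$ is negligible, then $\mathsf A+\mathsf N$ has pressure $\mathsf p$.

(ii) Let $Z$ be sub-Gaussian. If $\|B\|\lesssim R^{-\delta}$ and $\|B\|_\HS^2\lesssim TR^{-2\gamma-1-\delta}+c_R$ for some $\delta>0$, then $\|BZ\|^2$ is negligible.

(iii) If $Z$ is sub-Gaussian, $h$ is independent of $Z$ and $\|h\|^2$ is negligible, then $Z(h)$ is negligible.

(iv) $S_0-S_\sigma$ is negligible.
\end{lem}

\begin{proof}
For conjugate exponents $s$ and $s'$, H\"older's inequality gives
\begin{align*}
\E e^{\lambda(\mathsf A+\mathsf N)}&\le(\E e^{s\lambda\mathsf A})^{1/s}(\E e^{s'\lambda\mathsf N})^{1/s'},\\
\E e^{\lambda\mathsf A/s}&\le(\E e^{\lambda(\mathsf A+\mathsf N)})^{1/s}(\E e^{-s'\lambda\mathsf N/s})^{1/s'}.
\end{align*}
Letting $T\to\infty$, then $R\to\infty$, then $s\to1$ proves (i). Part (ii) follows from \eqref{quad}, and (iii) follows by conditioning on $h$.

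For (iv), Plancherel's theorem gives $\int|\hat P|^2d\omega\le C\ell^2T$. Hence
\[
0\le S_0-S_\sigma\le C\ell^2\sigma^3T+\|B_\sigma X\|^2,\qquad B_\sigma X=\one_{|k|<\sigma}\frac{\hat\varphi\;k\times\hat M}{(2\pi)^2\sqrt{\omega^2+k^2}}\in L^2(d\omega\,dk).
\]
Here $\|B_\sigma\|^2\lesssim\sigma^3$, by Plancherel's theorem, and
\[
\|B_\sigma\|_\HS^2\lesssim T\int_{|k|<\sigma}\frac{k^2\,d\omega\,dk}{\omega^2+k^2}\le CT\sigma^4 .
\]
Only fields with $F^e=0$ are involved, so (ii) applies.
\end{proof}

\subsection{Weak fields}

Let $\Sigma_T$ be the compression to $L^2([0,T];\R^6)$ of the Fourier multiplier $\Sigma(\omega)$. Choose $T_0=T_0(R)$ so large that $e^{-T_0L}u=\la\Psi,u\ra(\Psi+w_0)$, with $w_0\perp\Psi$ and $\|w_0\|\le1/2$.

\begin{prop}\label{weak}
Fix $C_0>0$. For large $R$ there is $\delta\lesssim\eta/\sigma=R^{-1/16}$ with the following property. If $h:[0,T]\to\R^6$ is measurable, supported in $[T_0,T-T_0]$ and bounded by $C_0\eta$, then
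\[
\big|\log\E e^{X(h)}-\tfrac12\la h,\Sigma_Th\ra\big|\le\delta\|h\|^2+c_R .
\]
\end{prop}

\begin{proof}
We may assume that $h$ is a step function, since Proposition \ref{subg} gives uniform integrability. The right side of the claim and $\la h,\Sigma_Th\ra$ are invariant under time reversal, so the ordering in \eqref{FK} may be reversed. Write
\begin{gather*}
K-K(h(t))=\mathsf V_t=\mathsf V'_t+\mathsf V''_t,\\
\mathsf V'_t=q\,h^e\cdot x+\tfrac{iq}2\,h^m\cdot(x\times\varpi_\sigma),\qquad\mathsf V''_t=\tfrac{q^2}8|h^m\times x|^2 .
\end{gather*}
Set $\|w\|_L=\|L^{1/2}w\|$. For $w,w'\perp\Psi$, the gap gives $\|w\|_1\le C\sigma^{-1/2}\|w\|_L$. Together with \eqref{dec}, this yields
\begin{equation}\label{Vb}
\begin{gathered}
|\la w',\mathsf V_tw\ra|\lesssim\frac\eta\sigma\|w'\|_L\|w\|_L,\qquad
|\la w,\mathsf V''_t\Psi\ra|\lesssim\frac\eta\sigma|h(t)|\,\|w\|_L,\\
|\la w,\mathsf V'_t\Psi\ra|+|\la\Psi,\mathsf V'_tw\ra|\lesssim|h(t)|\,\|w\|_L .
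\end{gathered}
\end{equation}

Let $\psi$ solve $\dot\psi=-(L-\mathsf V_t)\psi$ with $\psi(T_0)=\Psi+w_0$. Write $\psi=z(\Psi+w)$ with $w\perp\Psi$, and let $Q=1-|\Psi\ra\la\Psi|$. Then
\[
\dot z/z=m:=\la\Psi,\mathsf V_t(\Psi+w)\ra,\qquad\dot w=-Lw+Q\mathsf V_t\Psi+Q\mathsf V_tw-mw .
\]
As long as $\|w\|\le1$, we have $|m|\lesssim\eta$, and \eqref{Vb} gives
\[
\frac d{dt}\|w\|^2+\|w\|_L^2\lesssim|h(t)|^2 .
\]
Since $\|w\|_L^2\ge\sigma\|w\|^2/2$ and $\eta^2/\sigma$ is a negative power of $R$, the bound $\|w\|\le1/2$ persists. Thus $z$ never vanishes, and
\[
\int\|w\|_L^2\,dt\lesssim\|h\|^2+1 .
\]
By \eqref{FK}, $\E e^{X(h)}$ is the product of $z\,(1+\la w_0,w\ra)$, taken at time $T-T_0$, and a factor between $c_R^{-1}$ and $c_R$. Hence $\log\E e^{X(h)}=\mathrm{Re}\int m\,dt+O(c_R)$.

Let $w_1$ solve $\dot w_1=-Lw_1+\mathsf V'_t\Psi$ with $w_1(T_0)=0$. Then $w_2=w-w_1$ satisfies
\[
\dot w_2=-Lw_2+Q\mathsf V''_t\Psi+Q\mathsf V_tw-mw .
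\]
By \eqref{Vb},
\[
\frac d{dt}\|w_2\|^2+\|w_2\|_L^2\lesssim(\eta/\sigma)^2\big(|h(t)|^2+\|w\|_L^2\big),
\]
so that $\int\|w_2\|_L^2\,dt\lesssim(\eta/\sigma)^2\|h\|^2+1$. Now
\[
m=\la\Psi,\mathsf V''_t\Psi\ra+\la\Psi,\mathsf V'_tw_1\ra+\la\Psi,\mathsf V'_tw_2\ra+\la\Psi,\mathsf V''_tw\ra .
\]
By \eqref{Vb} and the Cauchy--Schwarz inequality, the integrals of the last two terms are $\lesssim(\eta/\sigma)\|h\|^2+c_R$. The first two terms contribute
\[
\int\la\Psi,\mathsf V''_t\Psi\ra\,dt+\iint_{s<t}\la\mathsf V_t'^*\Psi,e^{-(t-s)L}\mathsf V'_s\Psi\ra\,ds\,dt .
\]
By $O(3)$-invariance, the electric and magnetic correlation matrices are multiples of the identity, and the mixed ones vanish. Since $e^{-\lambda|t|}$ has Fourier transform $2\lambda/(\lambda^2+\omega^2)$, this contribution equals $\frac12\la h,\Sigma_Th\ra$.
\end{proof}

\subsection{Replacement of the atom by a Gaussian process}

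Let $G$ be the centered Gaussian functional on $L^2([0,T];\R^6)$ with covariance $\Sigma_T$. It exists and is sub-Gaussian, by Proposition \ref{susc}.

\begin{prop}\label{repl}
Let $Z$ be a sub-Gaussian functional on a real Hilbert space $\mathcal X$, independent of $X$ and $G$. Let $B:\mathcal X\to L^2([0,T];\R^6)$ be given by $(Bf)(t)=B_tf$. Assume that, for $t\in[0,T]$ and $s\in[0,1)$,
\begin{equation}\label{star}
\|B_t\|^2\lesssim R^{-2\gamma-1},\qquad\sum_{n=0}^{T-1}|B_{n+s}f|^2\lesssim R^{-2\gamma}\|f\|^2 .
\end{equation}
If $G(BZ)$ has pressure $\mathsf p$, then so has $X(BZ)$.
\end{prop}

\begin{proof}
Put $h=BZ$. We first show that $\int|h|^2\one_{|h|>\eta}\,dt$ is negligible. Let $\Lambda=R^{2\gamma-1/16}$ and $\epsilon=e^{-\Lambda\eta^2/4}=\exp(-R^{1/16}/4)$. For $|\lambda|\lesssim1$ and large $R$,
\[
\exp(\lambda|h|^2\one_{|h|>\eta})\le1+\epsilon\,e^{\Lambda|h|^2/2}.
\]
Write $t=n+s$, use Jensen's inequality in $s$, and expand the product over $n$. This gives
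\[
\E\exp\Big(\lambda\int_0^T|h|^2\one_{|h|>\eta}\,dt\Big)\le\int_0^1ds\sum_{I\subset\{0,\dots,T-1\}}\epsilon^{|I|}\,\E\exp\Big(\frac\Lambda2\sum_{n\in I}|B_{n+s}Z|^2\Big).
\]
By \eqref{star} and \eqref{quad}, the last expectation is at most $c_R2^{|I|}$. The sum is therefore at most $c_R(1+2\epsilon)^T$, which proves the claim.

Let $\bar h(t)=h(t)$ if $t\in[T_0,T-T_0]$ and $|h(t)|\le\eta$, and let $\bar h(t)=0$ otherwise. By \eqref{star}, $\|B\|^2\lesssim R^{-2\gamma}$ and $\|B\|_\HS^2\lesssim TR^{-2\gamma-1}$. By Lemma \ref{negl}(ii), the integral of $|h|^2$ outside $[T_0,T-T_0]$ is negligible, and so is $\delta\|h\|^2$. Hence $\|h-\bar h\|^2$ is negligible. By Lemma \ref{negl}(iii), so are $X(h-\bar h)$ and $G(h-\bar h)$.

Fix $\lambda$. Conditioning on $Z$ and applying Proposition \ref{weak} to $\lambda\bar h$, we obtain
\[
c_R^{-1}\,\E e^{\lambda G(\bar h)-\delta\lambda^2\|h\|^2}\le\E e^{\lambda X(\bar h)}\le c_R\,\E e^{\lambda G(\bar h)+\delta\lambda^2\|h\|^2}.
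\]
Lemma \ref{negl}(i) now shows successively that $G(\bar h)$, $X(\bar h)$ and $X(h)$ have pressure $\mathsf p$.
\end{proof}

\section{The Casimir--Polder laws}\label{S6}

\subsection{Proof of Theorem \ref{T2}}

Here $\gamma=3/2$. Let $\zeta$ be a standard Gaussian functional on $\cN(\Omega_R)$, so that $\exp(\frac12\|B^*X\|^2)$ is the average of $e^{X(B\zeta)}$ over $\zeta$. \medskip

\noindent\textbf{The localized atom.} By Lemma \ref{FKO} and \eqref{energy},
\begin{equation}\label{wall}
\inf\spec H_{\Omega,\ell}-E_{\sigma,\ell}=-\lim_{T\to\infty}T^{-1}\log\E\exp\big(X(B\zeta)-(S_0-S_\sigma)\big).
\end{equation}
The range of $B$ lies in $\cK$. Let $(B_0F)(t)=F(t,0)$. By \eqref{mean}, $B_0$ satisfies \eqref{star}, and $\|B-B_0\|_\HS^2\lesssim TR^{-6}$. By \eqref{Bnorm} and Lemma \ref{negl}, the exponent in \eqref{wall} differs from $X(B_0\zeta)$ by a negligible term. By Proposition \ref{repl}, it suffices to compute the pressure of $G(B_0\zeta)$. We have
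\[
\log\E e^{\lambda G(B_0\zeta)}=-\tfrac12\log\det(1-\lambda^2B_0^*\Sigma_TB_0)=\tfrac{\lambda^2}2\tr(\Sigma_TB_0B_0^*)\big(1+O(R^{-3})\big).
\]

The space $\cN(\Omega)$ is invariant under time translations, and $F\mapsto R^{-2}F(\cdot/R)$ maps it unitarily onto $\cN(\Omega_R)$. By Bochner's theorem, $B_0B_0^*$ has kernel
\[
R^{-4}\int e^{i\omega(t-s)/R}\,d\mathsf m(\omega).
\]
Here $\mathsf m$ is a finite positive matrix-valued measure, independent of $R$. The diagonal blocks of $\mathsf m(\R)$ have traces $\kappa_E$ and $\kappa_M$. Since $\Sigma$ is bounded and continuous,
\[
\lim_{T\to\infty}T^{-1}\tr(\Sigma_TB_0B_0^*)=R^{-4}\int\tr\big(\Sigma(\omega/R)\,d\mathsf m(\omega)\big).
\]
By Proposition \ref{susc} and dominated convergence, the pressure is $\mathsf p=\frac12(\kappa_E\alpha_E-\kappa_M\alpha_M)$. With \eqref{Eref}, we obtain
\begin{equation}\label{wall2}
\inf\spec H_{\Omega,\ell}=E_\at-(\mathsf p+o(1))R^{-4}.
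\end{equation}

\noindent\textbf{Removal of the localization.} Let $V'=c\one_{\{|x|\le r_0\}}$ be such that $H_\at+V'\ge E_\at+3\lambda_0$. We use Section \ref{S3} with the radius $\theta R$ in place of $\ell$. On this ball,
\[
\sup|U_F|+\tfrac12\sup|b_F|^2\le R^{-1/2}+CR^{5/2}\|F\|^2 .
\]
The formula \eqref{FK}, with $\sigma=0$ and $V'$ added, therefore gives
\[
\int d\mathbb P\,e^{-\int(V+V')-S_0+X(F)}\le\|u\|^2\exp\big(-T(E_\at+3\lambda_0-R^{-1/2})+CR^{5/2}\|F\|^2\big)
\]
for $F\in\cK_{\theta R}$. Take $F=B\zeta$ and average over $\zeta$. By \eqref{Bnorm} and \eqref{quad}, the last term contributes at most $\exp(CTR^{-3/2})$. Lemma \ref{FKO} yields
\[
H_\Omega(R)+V'\ge E_\at+3\lambda_0-CR^{-1/2}.
\]
On the other hand, $E_\Omega(R)\le E_\at+o(1)$ by \eqref{wall2}. Thus Lemma \ref{loc} applies to $H_\Omega(R)$, with $\lambda_0/2$ in place of $\lambda_0$, uniformly for large $R$. Since $\ell=(\log R)^2$, it shows that $\inf\spec H_{\Omega,\ell}-E_\Omega(R)$ decays faster than any power of $R$. This proves the limit. The last two assertions of the theorem are verified in Appendix \ref{A}. \qed

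\subsection{Proof of Theorem \ref{T3}}

Here $\gamma=3$. Let $E_\ell(R)$ be the bottom of the spectrum of the Dirichlet restriction of $H(R)$ to $\B_\ell\times(\br+\B_\ell)$. \medskip

\noindent\textbf{The mutual action.} We close the path of each electron at its own nucleus. Let $Y$ be an independent copy of $X$, describing the second electron relative to $\br$, and mark the other quantities of this electron by primes. The two-electron versions of \eqref{FK} and \eqref{energy} give
\begin{equation}\label{two}
E_\ell(R)-2E_{\sigma,\ell}=-\lim_{T\to\infty}T^{-1}\log\E\exp\big(-W-(S_0-S_\sigma)-(S_0'-S_\sigma')\big),
\end{equation}
where
\[
W=\int\frac{d\omega\,dk}{(2\pi)^4}\,\hat\varphi^2e^{-ik\cdot\br}\Big(\frac{\overline{(\omega\hat P^\perp+k\times\hat M)}\cdot(\omega\hat P'^\perp+k\times\hat M')}{\omega^2+k^2}+\overline{\hat P^\parallel}\cdot\hat P'^\parallel\Big).
\]
The first term is the cross term of the action. The second is the electrostatic energy between the atoms. Indeed, the charge density of an atom has Fourier transform $-ik\cdot\hat P$, and at these distances $v$ equals the smeared Coulomb potential, by Newton's theorem.

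The smeared polarizations of the two atoms have disjoint supports, so
\[
\int\hat\varphi^2e^{-ik\cdot\br}\,\overline{\hat P}\cdot\hat P'\,d\omega\,dk=0 .
\]
After subtracting this, $W$ becomes the pairing of $(\hat P,\hat M)$ with $(\hat P',\hat M')$ through the matrix
\[
\frac{\hat\varphi^2e^{-ik\cdot\br}}{\omega^2+k^2}\begin{pmatrix}kk^T-k^2&\omega\,k\times\\-\omega\,k\times&k^2-kk^T\end{pmatrix}.
\]
Thus $W=X(\mathsf CY)$, where $\mathsf C$ has the kernel $(\varphi*\varphi*\cC)(t-s,z-z'-\br)$ and
\begin{equation}\label{cC}
\cC(t,x)=\begin{pmatrix}\Delta-\nabla\nabla^T&-\partial_t\curl\\\partial_t\curl&\nabla\nabla^T-\Delta\end{pmatrix}\frac1{4\pi^2(t^2+|x|^2)}.
\end{equation}
This step is justified because the Fourier integral converges in $\cK_\ell\otimes\cK_\ell$, and $X\otimes Y$ is continuous from this space to $L^2(\mathbb P\otimes\mathbb P)$. The electric parts of the kernel are divergence free in $z$ and in $z'$, so it belongs to $\cK\otimes\cK$. \medskip

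\noindent\textbf{The localized atoms.} For $|x|\ge R/2$ we have $|\nabla^n\cC(t,x)|\le C_n(R+|t|)^{-4-n}$. Let $\mathsf C_0$ be the operator on $L^2([0,T];\R^6)$ with kernel $\cC(t-s,-\br)$. The kernels of $\mathsf C$ and $\mathsf C_0$ differ, as elements of $\cK\otimes\cK$, by an operator of norm $\lesssim R^{-4}$ and squared Hilbert--Schmidt norm $\lesssim TR^{-9}$. By Lemma \ref{negl}, the exponent in \eqref{two} differs from $-X(\mathsf C_0Y)$ by a negligible term.

Both $\mathsf C_0$ and $\mathsf C_0^*$ satisfy \eqref{star}, by Schur's test. We apply Proposition \ref{repl} twice. First we replace $X(\mathsf C_0Y)$ by $G(\mathsf C_0Y)=Y(\mathsf C_0^*G)$. Then we replace the latter by $G'(\mathsf C_0^*G)$, where $G'$ is an independent copy of $G$. With $\mathsf D=\Sigma_T^{1/2}\mathsf C_0\Sigma_T^{1/2}$, we have
\[
\log\E e^{\lambda G'(\mathsf C_0^*G)}=-\tfrac12\log\det(1-\lambda^2\mathsf D^*\mathsf D)=\tfrac{\lambda^2}2\|\mathsf D\|_\HS^2\big(1+O(R^{-6})\big).
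\]
The kernel of $\mathsf C_0$ is bounded and integrable in $t-s$. The kernel of $\Sigma$ is a Dirac mass plus an integrable function. Hence
\begin{equation}\label{trace}
\lim_{T\to\infty}\frac{\|\mathsf D\|_\HS^2}{2T}=\frac12\int\frac{d\omega}{2\pi}\tr\big(\Sigma(\omega)\hat\cC(\omega)\Sigma(\omega)\hat\cC(\omega)^*\big),
\end{equation}
where $\hat\cC$ is the Fourier transform of $\cC(\cdot,-\br)$. In Appendix \ref{A} we show that \eqref{trace} equals $(\mathsf p+o(1))R^{-7}$, with
\[
\mathsf p=\frac{23(\alpha_E^2+\alpha_M^2)-14\alpha_E\alpha_M}{64\pi^3}.
\]
With \eqref{Eref}, we conclude that
\begin{equation}\label{two2}
E_\ell(R)=2E_\at-(\mathsf p+o(1))R^{-7}.
\end{equation}

\noindent\textbf{Removal of the localization.} Let $d_1=\min_j|x_j|$, $d_2=\min_j|x_j-\br|$ and $d=\max(d_1,d_2)$. For $r_0\le R$, take an IMS partition of unity with gradients $O(1/r_0)$, supported in the sets $\{d\le r_0\}$, $\{d_1\ge r_0/2\}$ and $\{d_2\ge r_0/2\}$. On each of the last two sets, $H(R)$ differs by $O(1/r_0)$ from a translate of $H_-$. Therefore
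\[
H(R)+c\one_{\{d\le r_0\}}\ge\min\big(E(R)+c,\;E_--C/r_0\big)-C/r_0^2 .
\]
By \eqref{two2}, $E(R)\le2E_\at+o(1)$. Under Hypothesis \ref{h2}, Lemma \ref{loc} thus applies uniformly for large $R$.

The set $\{d<\ell\}$ is the disjoint union of $\B_\ell\times(\br+\B_\ell)$ and its image under exchange of the electrons. Hence $E_\ell(R)-E(R)$ decays faster than any power of $R$, and the limit follows. Finally, symmetrizing or antisymmetrizing a trial function supported in one component does not change its energy. So the energies in both symmetry sectors lie between $E(R)$ and $E_\ell(R)$. \qed

\appendix

\section{The constants}\label{A}

\noindent\textbf{The conductor.} For $\Omega=\{x_3>-1\}$, the method of images gives
\[
\sum_nF_n(0,0)F_n(0,0)^T=-\cC(0,2n_3)\diag(-1,-1,1,1,1,-1).
\]
By \eqref{cC}, the electric and magnetic diagonal blocks of $\cC(0,2n_3)$ are $\pm(16\pi^2)^{-1}\diag(1,1,-1)$, respectively. Hence $\kappa_E=\kappa_M=3/(16\pi^2)$.

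Suppose now that a general conductor has an interior point $y$. Let $\chi$ be a radial mollifier on $\R^4$, centered at $(0,y)$, whose support does not meet $\R\times\Omega$. The projection of $(\chi n_1,0)$ onto $\cZ(\R^3)$ belongs to $\cN(\Omega)$. Its value at the origin is $\cC(0,-y)(n_1,0)$, whose electric part is not zero. Thus $\kappa_E(\Omega)>0$. \medskip

\noindent\textbf{Two atoms.} The time Fourier transform of $(4\pi^2(t^2+|x|^2))^{-1}$ is $e^{-|\omega||x|}/(4\pi|x|)$. Put $s=|\omega|R$. Up to sign, each diagonal block of $\hat\cC(\omega)$ is
\[
\frac{e^{-s}}{4\pi R^3}\diag\big(1+s+s^2,\;1+s+s^2,\;-2-2s\big).
\]
Each off-diagonal block has squared Hilbert--Schmidt norm $2s^2(1+s)^2e^{-2s}/(4\pi R^3)^2$. Therefore \eqref{trace} equals
\[
\frac1{16\pi^3R^7}\int_0^\infty e^{-2s}\Big[(\alpha^2+\beta^2)(3+6s+5s^2+2s^3+s^4)+2\alpha\beta\,s^2(1+s)^2\Big]ds,
\]
with $\alpha$ and $\beta$ evaluated at $s/R$. The two polynomials have integrals $23/4$ and $7/4$ against $e^{-2s}$. Proposition \ref{susc} and dominated convergence give the stated value of $\mathsf p$.

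\section{The dissociation hypothesis}\label{AB}

For compactly supported trial functions, the expectation of $H(R)$ tends to that of $H_-$. Hence $\limsup E(R)\le E_-$, and the conclusion of Theorem \ref{T3} fails if $E_-<2E_\at$.

Let $v$ be the Coulomb potential, and let $\varphi=\Lambda^3\varphi_0(\Lambda\,\cdot)$ with $\varphi_0$ fixed. Denote by $E_-^0$ and $E_\at^0$ the energies without the radiation field. The diamagnetic inequality gives $E_-\ge E_-^0$, and the photon vacuum gives $E_\at\le E_\at^0+Cq^2\Lambda^2$. By scaling and the strict positivity of the repulsion, $E_-^0-2E_\at^0$ is a positive multiple of $q^4$. So Hypothesis \ref{h2} holds for every $q$, provided $\Lambda/|q|$ is below a constant depending on $\varphi_0$. The inverse Bohr radius is $q^2/4\pi$, so for small $q$ this allows cutoffs far above it.

Let now $v$ be the smeared Coulomb potential, with $\varphi$ fixed. Since $v$ is positive definite,
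\[
v(x_1-x_2)-v(x_1)-v(x_2)\ge-\tfrac32v(0),
\]
so $E_-\ge-\frac32q^2v(0)$. Given $\epsilon>0$, choose a field state of finite energy in which $A(0)^2$ has expectation less than $\epsilon$, and localize the electron sufficiently close to $0$. This gives $E_\at\le-q^2v(0)+C\epsilon q^2+C_\epsilon$, with $C_\epsilon$ independent of $q$. Hence Hypothesis \ref{h2} holds for all sufficiently large $|q|$.

\end{document}
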